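\documentclass[oneside,11pt]{amsart}
\usepackage[a4paper,width=170mm,top=27mm,bottom=27mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\pt}{\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\vare}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\mq}{\mathsf q}
\newcommand{\ms}{\mathsf s}
\newcommand{\mpp}{\mathsf p}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}

\title[Non-uniqueness for the cubic NLS]
{Non-uniqueness for the cubic nonlinear Schr\"odinger equation in the energy space of a three-dimensional domain}
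\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a bounded domain $\Omega\subset\R^3$, smooth except at one boundary point, on which the cubic nonlinear Schr\"odinger equation has two different finite-energy weak solutions for every initial datum in a dense subset of $H^1_0(\Omega)$. The equation is energy-subcritical and may be defocusing. Thus the uniqueness question left open by the energy method on general domains has a negative answer in dimension three. The same holds on $\T^3$ after adding a nonnegative potential which is singular at one point. The domain is an infinite chain of shrinking boxes joined by small windows. We show that every finite-energy solution with suitable data follows a chain of weakly coupled unstable three-mode systems. Along this chain a choice of sign travels from infinite frequency to a fixed frequency in finite time.
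\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega\subset\R^3$ be a domain. We study the cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
(i\pt_t+\Delta)u=\mu|u|^2u,\qquad \mu=\pm1,
\end{equation}
on $\Omega$ with Dirichlet boundary conditions. A \emph{weak solution} on $[0,T]$ is a function $u\in L^\infty_tH^1_0\cap C_tL^2$ which satisfies \eqref{nls} in the sense of distributions. We call it an \emph{energy solution} if, for all $t$,
\[
\|u(t)\|_{L^2}=\|u(0)\|_{L^2},\qquad E(u(t))\le E(u(0)),\qquad\text{where }
E(u)=\int\tfrac12|\nabla u|^2+\tfrac\mu4|u|^4\,dx .
\]
Energy solutions exist for all data in $H^1_0(\Omega)$, locally in time, and globally if $\mu=1$. Our main result is that they need not be unique.

\begin{theorem}\label{main}
Let $\mu=\pm1$. There are a bounded domain $\Omega\subset\R^3$, whose boundary is smooth except at one point, and a dense set $\mathcal D\subset H^1_0(\Omega)$ such that the following holds for every $u_0\in\mathcal D$.
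\begin{enumerate}
\item[(i)] There are $T>0$ and two energy solutions $u^+,u^-$ on $[0,T]$ with $u^\pm(0)=u_0$ which do not coincide on any interval $[0,T']$, $T'>0$. If $\mu=1$, then $T$ is arbitrary.
\item[(ii)] There are data $u_0^{\pm,N}\to u_0$ in $H^1_0(\Omega)$ with the following property. If $T>0$ and $u^{\pm,N}$ are any weak solutions on $[0,T]$ with these data, bounded in $L^\infty_tH^1_0$ uniformly in $N$, then
\[
\liminf_{N\to\infty}\ \sup_{0\le t\le T}\|u^{+,N}(t)-u^{-,N}(t)\|_{L^2}>0 .
\]
\end{enumerate}
\end{theorem}

By (ii), no auxiliary space can restore well-posedness: no nonempty open subset of $H^1_0(\Omega)$ carries a continuous solution map into $C([0,T];H^1_0)$.

There is a version on the torus. For $x_\infty\in\T^3$ and $0\le V\in C^\infty(\T^3\setminus\{x_\infty\})$, let $\mathcal E_V$ be the completion of $C_c^\infty(\T^3\setminus\{x_\infty\})$ in the norm $(\int|\nabla u|^2+(1+V)|u|^2)^{1/2}$.

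\begin{theorem}\label{torus}
There are such $x_\infty$ and $V$ for which the conclusions of Theorem \ref{main} hold for the equation $(i\pt_t+\Delta-V)u=\mu|u|^2u$ on $\T^3$, with $\mathcal E_V$ in place of $H^1_0(\Omega)$ and with $\frac12\int V|u|^2$ added to the energy.
\end{theorem}

\begin{remark}
We do not prove that $u^\pm$ conserve the energy, and we say nothing about domains which are smooth everywhere. The singular point is essential for our construction.
\end{remark}

\subsection{Historical background}
On a general domain, weak solutions of \eqref{nls} are obtained by compactness, an argument going back to Lions \cite{Lions}. This gives no uniqueness. Chapter 3 of Cazenave's book \cite{Caz} shows that uniqueness is the only missing ingredient: once it is known, conservation of energy, continuity in $H^1_0$ and continuous dependence on the data all follow.

In dimension one, uniqueness follows from the embedding $H^1\subset L^\infty$. In dimension two, Brezis and Gallouet \cite{BG} obtained global $H^2$ solutions of the cubic equation. Vladimirov \cite{Vla} and Ogawa and Ozawa \cite{OO} proved uniqueness of its weak solutions, by an argument which uses no property of the domain. In dimension three, the known proofs rest on dispersive estimates and hence on the geometry. They cover $\R^3$ (see \cite{Kato,Caz}), closed manifolds \cite{BGT1} and some exterior domains \cite{PV}. To our knowledge it has remained open whether uniqueness holds on every three-dimensional domain.

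Where dispersion is available, uniqueness has been pushed far below the energy space. For tori we mention Herr and Sohinger \cite{HS}, Kishimoto \cite{Kis} and Chen and Holmer \cite{CH}. For weak solutions of the energy-critical equation, see Chen, Holmer and Shen \cite{CHS}. Luo and Zheng recently reached the scaling-critical class $C_tH^{1/2}$ for \eqref{nls}, on $\R^3$ in \cite{LZ2} and on $\T^3$ in \cite{LZ1}. The starting point of the present paper is the question of how much of \cite{LZ1} depends on the geometry. Weak solutions lie in $C_tH^s$ for every $s<1$. Theorems \ref{main} and \ref{torus} therefore show that the result of \cite{LZ1} can fail, in another geometry, even with almost half a derivative more.

In the negative direction, Christ \cite{Chr} and Peng \cite{Peng} constructed non-unique periodic solutions at regularities so low that the cubic term needs a special interpretation. Burq, G\'erard and Tzvetkov \cite{BGT2,BGT3} showed that concentrating eigenfunctions on spheres and on the disc can destroy the uniform continuity of the flow above the scaling index. Those examples do not produce two solutions with the same data. We know of no earlier example of non-uniqueness for an energy-subcritical NLS in its energy space.

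\subsection{New challenges in the energy class}
The cubic term is compact on bounded subsets of $H^1_0$, so high frequencies exert only a tiny force on low ones. This rules out schemes in which high frequencies cancel a force of order one. The tiny force must instead be amplified by an instability, and this must happen at infinitely many scales within a finite time.

A second difficulty is that no well-posedness theory is available. By the time a given scale reacts, the much smaller scales have evolved for a very long time in their own units, and we know nothing about them except the energy bound. All our estimates must therefore hold for an arbitrary weak solution.

\subsection{Strategy for proving the main result}
The domain is a chain of boxes of size $r_n=\rho^n$. For each $n$, three consecutive boxes share the eigenvalue $\ld_*r_n^{-2}$. We call the three corresponding modes \emph{stage $n$}, and we give them energy about $r_n^{2\gamma}$, with $\gamma$ small. They evolve nonlinearly at the rate $\omega_n=r_n^{2\gamma-1}$, and the windows are sized so that tunnelling between the three boxes has the same rate. Consecutive stages share one long box, where each shifts the frequency of the other by a small amount.

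Since $\omega_n\ll r_n^{-2}$, only resonant interactions matter. We choose the side lengths so that these interactions have conservation laws which keep all other modes empty. Since $\gamma$ is small, the global energy bound is almost sharp at every scale, and it controls all errors. In this way every weak solution is described by an explicit system of ordinary differential equations.

In that system each stage sits at a saddle point with two homoclinic loops. When stage $n$ runs through one loop, it pushes stage $n-1$ towards the corresponding loop, which is reached after a time $O(1/\omega_n)$. As $\sum1/\omega_n<\infty$, the choice of a loop descends from $n=\infty$ in finite time.

Several ingredients have antecedents. That errors may descend from arbitrarily small scales in finite time was proposed by Lorenz \cite{Lor}. Related cascades yield non-uniqueness in fluid equations in work of Palasek \cite{Pal} and of Coiculescu and Palasek \cite{CP}. The design of a chain of resonant subsystems follows the spirit of \cite{CKSTT} and \cite{Tao}. The conservation laws are of the kind used by Staffilani and Wilson \cite{SW} on irrational tori, and the saddle is that of the self-trapping dimer \cite{ELS}. The domain is a variant of the classical rooms and passages, and the window correctors come from Rayleigh's theory of small apertures.

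\subsubsection*{Outline of the paper}
Section \ref{sec2} defines the domain and deduces both theorems from Propositions \ref{prop:av} and \ref{prop:chain}. These are proved in Sections \ref{sec3} and \ref{sec4}.

\subsection{Notation}
We write $\la f,g\ra=\int f\bar g$ and $F(u)=|u|^2u$. Functions in $H^1_0$ of an open set are extended by zero. The symbol $A\lesssim B$ means $A\le CB$, and $A\sim B$ means that both $A\lesssim B$ and $B\lesssim A$ hold.

\subsection{AI disclosure}
This manuscript, including its proofs, was produced by an AI model and has not been independently refereed.

\section{Proof of Theorems \ref{main} and \ref{torus}}\label{sec2}

\subsection{The domain}
We begin with a model problem for one window. Let $\Gamma$ be an open disc of radius $h$ in a horizontal plane $\Pi$. Let $\mathcal H_\Gamma$ be the closure of $C_c^\infty(\R^3\setminus(\Pi\setminus\Gamma))$ in the norm $\|\nabla\phi\|_{L^2}$. The trace inequality $\|\phi\|_{L^4(\Pi)}\lesssim\|\nabla\phi\|_{L^2}$ gives
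\begin{equation}\label{trace}
\|\phi\|_{L^1(\Gamma)}\lesssim h^{3/2}\|\nabla\phi\|_{L^2}.
\end{equation}
Hence for each real $\theta\in L^\infty(\Gamma)$ there is a unique $W[\theta]\in\mathcal H_\Gamma$ with
\begin{equation}\label{W}
\int\nabla W[\theta]\cdot\nabla\phi=\int_\Gamma\theta\phi\qquad\text{for all }\phi\in\mathcal H_\Gamma .
\end{equation}
By scaling, $\int_\Gamma W[1]=\|\nabla W[1]\|_{L^2}^2=c_0h^3$ with an absolute constant $c_0>0$.

Let $\gamma\in(0,1/4)$ be a small absolute constant, fixed in Section \ref{sec3}. Let $m$ be a large odd integer and $\vare=1/m$. Put
\begin{gather*}
\ld_*=9+\sqrt2+\sqrt3,\qquad (\nu_1,\nu_2,\nu_3)=(\sqrt5,\sqrt7,\ld_*-\sqrt5-\sqrt7),\qquad \rho^2=\frac{\ld_*}{\ld_*+7},\\
r_n=\rho^n,\qquad \omega_n=r_n^{2\gamma-1},\qquad Q=\omega_{n+1}/\omega_n>1 .
\end{gather*}
Set $(\alpha,\beta)=(2,1)$ if $\mu=1$ and $(\alpha,\beta)=(2^{-1/2},2^{3/2})$ if $\mu=-1$, so that
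\begin{equation}\label{ab}
2\alpha^2-\beta^2=7\mu,\qquad \alpha\beta=2 .
\end{equation}
The boxes
\[
S=\prod_{i=1}^3(0,\pi\nu_i^{-1/2}),\qquad B=(0,\pi m)\times(0,2^{-1/4}\pi)\times(0,3^{-1/4}\pi)
\]
have the Dirichlet eigenvalues $\sum_i\nu_ik_i^2$ and $m^{-2}k_1^2+\sqrt2\,k_2^2+\sqrt3\,k_3^2$, respectively, where $k_1,k_2,k_3\ge1$. Let $S_n$ and $B_n$, the boxes of \emph{level} $n$, be translates of $r_nS$ and $r_nB$. A \emph{mode} $k$ consists of a box and a triple $(k_1,k_2,k_3)$. We write $e_k$ for the corresponding $L^2$-normalized product of sines and $\ld_k$ for its eigenvalue. The \emph{principal modes} of stage $n$ are
\[
\mq_n=(4m,1,1)\text{ in }B_{n-1},\qquad \ms_n=(1,1,1)\text{ in }S_n,\qquad \mpp_n=(3m,1,1)\text{ in }B_n .
\]
All three have the eigenvalue $\ld_*r_n^{-2}$.

We stack the boxes in the $x_3$ direction in the order $B_{n_0},S_{n_0+1},B_{n_0+1},S_{n_0+2},\dots$. The top face of each box and the bottom face of the next lie in one plane, and we join the two boxes through an open disc $\Gamma$ contained in both faces. This \emph{window} has center $x_\Gamma$ and radius $h_\Gamma$. Let $\Gamma_n^-$ join $B_{n-1}$ to $S_n$, and let $\Gamma_n^+$ join $S_n$ to $B_n$. For a mode $k$ of a box adjacent to $\Gamma$, let $\pt e_k$ be the inward normal derivative on $\Gamma$ and put
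\[
b_k^\Gamma=(c_0h_\Gamma^3)^{1/2}\,\pt e_k(x_\Gamma).
\]
For all other modes put $b_k^\Gamma=0$. The horizontal positions of the boxes and the windows are fixed by three conditions.
\begin{enumerate}
\item[(W1)] The point $x_\Gamma$ lies on the middle plane $\{x_2=\mathrm{const}\}$ of both boxes. Hence $b_k^\Gamma=0$ if $k_2$ is even.
\item[(W2)] In the coordinates of $B$, the first coordinate of $x_\Gamma$ is $\pi/3$ for $\Gamma_n^-$ and $\pi/2$ for $\Gamma_n^+$. Hence $b^{\Gamma_n^-}_{\mpp_{n-1}}=b^{\Gamma_n^+}_{\mq_{n+1}}=0$.
\item[(W3)] $b^{\Gamma_n^\pm}_{\ms_n}=\alpha\omega_n^{1/2}$ and $b^{\Gamma_n^-}_{\mq_n}=b^{\Gamma_n^+}_{\mpp_n}=\beta\omega_n^{1/2}$.
\end{enumerate}
To achieve (W3), note that $\pt e_{\mq_n}(x_{\Gamma_n^-})$ and $\pt e_{\mpp_n}(x_{\Gamma_n^+})$ have size $m^{-1/2}r_n^{-5/2}$. We choose the signs of the eigenfunctions so that these numbers and $e_{\ms_n}$ are positive. For large $m$, we obtain the ratio $\alpha/\beta$ by placing $x_\Gamma$ suitably close to an edge of the face of $S_n$, at a position which does not depend on $n$ in the coordinates of $S$. Then (W3) determines the radii, and for fixed $m$
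\begin{equation}\label{radius}
(h_\Gamma/r_n)^3\sim\omega_nr_n^2=r_n^{1+2\gamma}.
\end{equation}
So the windows fit into the faces if $n_0$ is large. Let $\Omega_0$ be the union of all boxes and windows. It is a bounded domain, and the boxes converge to a point $x_\infty$.

For each window $\Gamma=\Gamma_n^\pm$ take a ball around $x_\Gamma$ of radius $\sim r_n$ which is covered by the two adjacent closed boxes and meets none of their other faces. Let $\chi_\Gamma$ be a rescaled standard cutoff, supported in this ball and equal to one on the concentric half ball. We correct the eigenfunctions by
\[
\tilde e_k=e_k+\sum_\Gamma\chi_\Gamma W[\pt e_k]\in H^1_0(\Omega_0),
\]
where the sum runs over the windows of the box of $k$. For each mode $k$ of level $n$ with $\ld_k\le r_n^{-3}$, choose a real $\varphi_k\in C_c^\infty(\Omega_0)$, supported in the closures of its box and the neighboring boxes, with
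\[
\|\varphi_k-\tilde e_k\|_{H^1}\le r_n^{10}.
\]
There are finitely many such modes in each box. So the supports of all $\varphi_k$ lie in a connected set $K\subset\Omega_0$ which is closed in $\R^3\setminus\{x_\infty\}$. Choose a smooth function $\psi:\R^3\setminus\{x_\infty\}\to[0,1]$, equal to one near $K$, whose support lies in $\Omega_0$. For a regular value $c\in(0,1)$ of $\psi$, let $\Omega$ be the component of $\{\psi>c\}$ which contains $K$. Then $\Omega\subset\Omega_0$, and $\pt\Omega$ is smooth away from $x_\infty$.

\subsection{Two key propositions}
Define $A_n\sim r_n^{1+\gamma}$ by $A_n^2\int e_{\ms_n}^4=\omega_n$, and put $\Phi_n=(\varphi_{\mq_n},\varphi_{\ms_n},\varphi_{\mpp_n})$. By Lemma \ref{lem:window} below, $\|\Phi_n\|_{L^2}\lesssim1$ and $\|A_n\Phi_n\|_{H^1}\lesssim r_n^\gamma$. We consider data of the form
\begin{equation}\label{data}
u(0)=f+\sum_{n\ge n_*}A_n\,Z_n^0\cdot\Phi_n,\qquad Z_n^0\in\C^3,\quad |Z_n^0|^2=14,
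\end{equation}
where $f$ vanishes on all boxes of level at least $n_*$. The amplitudes of stage $n$ are
\[
Z_n(t)=(q_n,s_n,p_n)(t)=A_n^{-1}e^{i\ld_*t/r_n^2}\la u(t),\Phi_n\ra .
\]
For $Z=(q,s,p)$ and $Z_\pm=(q_\pm,s_\pm,p_\pm)$ let
\begin{equation}\label{N}
\mathcal N(Z_-,Z,Z_+)=
\begin{pmatrix}
-\beta(\alpha s+\beta q)+\mu\vare(g_1|q|^2+g_2|p_-|^2)q\\
-\alpha(2\alpha s+\beta q+\beta p)+\mu|s|^2s\\
-\beta(\alpha s+\beta p)+\mu\vare(g_3|p|^2+g_4|q_+|^2)p
\end{pmatrix},
\end{equation}
where
\[
\vare\omega_n(g_1,g_2,g_3,g_4)=\Big(A_n^2\!\int e_{\mq_n}^4,\ 2A_{n-1}^2\!\int e_{\mq_n}^2e_{\mpp_{n-1}}^2,\ A_n^2\!\int e_{\mpp_n}^4,\ 2A_{n+1}^2\!\int e_{\mpp_n}^2e_{\mq_{n+1}}^2\Big).
\]
Each integral is an absolute constant divided by the volume of the box. So the $g_i$ are positive and independent of $n$ and $m$.

\begin{proposition}\label{prop:av}
Let $M,T_*>0$. Suppose that $u\in C([0,T];L^2)$ takes values in $H^1_0(\Omega_0)$, satisfies $\|\nabla u(t)\|_{L^2}\le M$, solves \eqref{nls} in the sense of distributions near $K$, and has data \eqref{data}. Put
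\[
\tilde Z_n(t)=Z_n^0-i\omega_n\int_0^t\mathcal N(Z_{n-1},Z_n,Z_{n+1})\,dt' .
\]
Then, for $n\ge n_*+10$ and $0\le t\le T_*/\omega_n\le T$,
\[
|Z_n(t)-\tilde Z_n(t)|+\big||\tilde Z_n(t)|^2-14\big|\le C(m,M,T_*)\,r_n^{\gamma}.
\]
\end{proposition}

Let $\Sigma\cong\C\mathbb P^2$ be the sphere $\{|Z|^2=14\}$ modulo phase rotations, with its standard metric. We have $\im(\mathcal N\cdot\bar Z)=0$. Moreover, $\mathcal N$ commutes with phase rotations of $Z$ and is unchanged by those of $Z_\pm$. So $-i\mathcal N$ induces a smooth field $\mathcal V(X_-,X,X_+)\in T_X\Sigma$.

\begin{proposition}\label{prop:chain}
For every sufficiently small $\vare$ there are points $X_\vare,P^+,P^-\in\Sigma$ and numbers $T_*,\eta,c_*>0$ with the following property. Let $n_1\le n_2\le N$. For each sign $\pm$, let $X_j^\pm$, $n_1-1\le j\le N+1$, be curves in $\Sigma$ with
\[
X^\pm_{n_1-1}\equiv X_\vare,\qquad X_j^\pm(0)=X_\vare\quad(n_1\le j<N),\qquad X_N^\pm(0)=P^\pm .
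\]
Assume that, for $n_1\le j\le N$ and $0\le t\le T_*/\omega_{\max(j,n_2)}$, the curve $X_j^\pm$ is $C^1$ and
\begin{equation}\label{chain}
\big|\omega_j^{-1}\dot X_j^\pm-\mathcal V(X^\pm_{j-1},X^\pm_j,X^\pm_{j+1})\big|\le\eta .
\end{equation}
Then, for every $n$ with $n_2\le n\le N$,
\[
\sup_{0\le t\le T_*/\omega_n}\dist\big(X_n^+(t),X_n^-(t)\big)\ge c_* .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $m$ so large that Proposition \ref{prop:chain} applies, and let $Z_\vare$ and $Z^\pm$ represent $X_\vare$ and $P^\pm$. Let $\mathcal D$ consist of the functions \eqref{data} with $f\in C_c^\infty(\Omega)$ and $Z_n^0=Z_\vare$ for all $n$. Since $n_*$ can be arbitrarily large, $\mathcal D$ is dense in $H^1_0(\Omega)$. Given $u_0\in\mathcal D$, define $u_0^{\pm,N}$ by replacing $Z_N^0$ with $Z^\pm$. Then $\|u_0^{\pm,N}-u_0\|_{H^1}\lesssim r_N^\gamma$.

Let $u^{\pm,N}$ be as in (ii), and apply Proposition \ref{prop:av} with $QT_*$ in place of $T_*$. For large $j$ and $t\le QT_*/\omega_j$, let $X_j^\pm(t)\in\Sigma$ be the class of the normalized vector $\tilde Z_j(t)$ of $u^{\pm,N}$. Since $\mathcal N$ is locally Lipschitz, the left side of \eqref{chain} is $O(r_j^\gamma)$ for $t\le T_*/\omega_j$. Choose $n_1$ so large that it is at most $\eta/2$ for all $j\ge n_1$. For $N\ge n_2\ge n_1$ and $t\le T_*/\omega_{n_2}$ we have
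\[
\dist(X^\pm_{n_1-1}(t),X_\vare)\lesssim\omega_{n_1}t\le T_*Q^{n_1-n_2}.
\]
So, if $n_2$ is large, \eqref{chain} still holds after we replace $X^\pm_{n_1-1}$ by the constant $X_\vare$. Neither $n_1$ nor $n_2$ depends on $N$. After increasing $n_2$ once more, Propositions \ref{prop:av} and \ref{prop:chain} show that the amplitudes $Z_n$ of the two solutions differ by a fixed amount at some time $t\le T_*/\omega_n$. Hence
\begin{equation}\label{sep}
\sup_{0\le t\le T_*/\omega_n}\|u^{+,N}(t)-u^{-,N}(t)\|_{L^2}\ge cA_n\qquad(n_2\le n\le N),
\end{equation}
with $c>0$ independent of $n$ and $N$. This proves (ii).

For (i) we use the standard existence theorem \cite[Theorem 3.3.5]{Caz}. It states that data in a bounded subset of $H^1_0$ have energy solutions on a common interval $[0,T]$, with a common bound in $L^\infty_tH^1_0$. If $\mu=1$, the energy gives such a bound for every $T$. Let $u^{\pm,N}$ be such solutions with data $u_0^{\pm,N}$. They are uniformly Lipschitz in time with values in $H^{-1}$, and $H^1_0(\Omega)$ embeds compactly in $L^4$. So along a subsequence they converge in $C([0,T];L^4)$ to weak solutions $u^\pm$ with data $u_0$. The limits conserve mass. They satisfy the energy inequality by lower semicontinuity, because $E(u_0^{\pm,N})\to E(u_0)$. Finally \eqref{sep} passes to the limit for every $n\ge n_2$, and $T_*/\omega_n\to0$.
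\end{proof}

\begin{proof}[Proof of Theorem \ref{torus}]
For large $n_0$ we may regard $\Omega_0$ as a subset of $\T^3$. Put $V=|\nabla\psi|^2$. Then $u\mapsto\psi u$ is bounded from $\mathcal E_V$ to $H^1_0(\Omega_0)$. Near $K$ we have $V=0$ and $\psi u=u$. Hence Proposition \ref{prop:av} applies to $\psi u$ whenever $u$ is a weak solution with data \eqref{data}, where now $f\in C_c^\infty(\T^3\setminus\{x_\infty\})$. This gives \eqref{sep} as before.

The space $\mathcal E_V$ embeds compactly in $L^4$, so energy solutions are obtained by Galerkin's method. Indeed, the approximations conserve mass and energy. As long as they are bounded in $\mathcal E_V$, they are uniformly H\"older continuous in time with values in $L^4$, and this closes the bound on a short interval. The limiting argument is unchanged.
\end{proof}

\section{Proof of Proposition \ref{prop:av}}\label{sec3}
We may assume that $n$ is large. Put $r=r_n$ and
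\[
v(\tau,y)=A_n^{-1}r^{3/2}u(r^2\tau,ry),\qquad \kappa=\omega_nr^2=r^{1+2\gamma},\qquad R=r^{-\gamma}.
\]
We rescale the boxes, the eigenvalues and the functions $e_k,\tilde e_k,\varphi_k$ accordingly. We preserve the $L^2$ norms and keep the notation. Then
\[
(i\pt_\tau+\Delta)v=\mu g\kappa F(v)\ \text{ near }K,\qquad \|\nabla v\|_{L^2}+\|v\|_{L^6}\lesssim R,\qquad 0\le\tau\le T_*/\kappa,
\]
where $g^{-1}=\int e_{\ms_n}^4$. Only boxes of level between $n-6$ and $n+6$ will occur. They have size $\sim1$, and by \eqref{radius} their windows have radius $h\sim\kappa^{1/3}$. In (W3), $\omega_n$ becomes $\kappa$. Implicit constants may depend on $m,M,T_*$, but all exponents are absolute.

We use two frequency cutoffs,
\[
\Lambda=R^{20},\qquad \Lambda_1=\Lambda^{28}.
\]
A quantity is called \emph{negligible} if it is $O(\kappa^{1/3}\Lambda_1^{C})$ with an absolute constant $C$. Finitely many such exponents $C$ occur. We fix $\gamma$ so small that every negligible quantity below is $O(\Lambda^{-1})$ and that $\Lambda_1\le r^{-1/4}$. In particular, $\varphi_k$ is defined whenever $\ld_k\le\Lambda_1^2$.

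The proof rests on three lemmas. Write $c_k=\la v,e_k\ra$. On a box $D$, let $P_Lv=\sum_{\ld_k\le L^2}c_ke_k$, the sum being over the modes of $D$.

\begin{lemma}[Window correctors]\label{lem:window}
We have $\|\tilde e_k-e_k\|_{H^1}\lesssim\ld_k^{1/2}\kappa^{1/2}$. Moreover,
\[
-\Delta\tilde e_k=\ld_k\tilde e_k+\kappa G_k\quad\text{in }H^{-1}(\Omega_0),\qquad \|G_k\|_{L^{4/3}}\lesssim\ld_k^{3/2},
\]
where $G_k$ is real and supported in the box of $k$ and its neighbors. If $\ld_l=\ld_k$, then
\begin{equation}\label{hop}
\la e_l,G_k\ra=-\kappa^{-1}\sum_\Gamma b_k^\Gamma b_l^\Gamma+O(\kappa^{1/3}\ld_k^{3/2}).
\end{equation}
\end{lemma}

\begin{lemma}[High modes]\label{lem:tail}
For $1\le L\le\Lambda_1$ and each box $D$,
\[
\|\nabla P_Lv\|_{L^2(D)}\lesssim R,\qquad \|v-P_Lv\|_{L^2(D)}\lesssim RL^{-1},\qquad \|v-P_Lv\|_{L^4(D)}\lesssim RL^{-1/4}.
\]
\end{lemma}

Call two different modes $k,l$ \emph{linked} if $\ld_k=\ld_l$ and $b_k^\Gamma b_l^\Gamma\ne0$ for some $\Gamma$.

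\begin{lemma}[Resonances]\label{lem:res}
\begin{enumerate}
\item[(i)] A sum of at most four numbers $\pm\ld_k$, with each $\ld_k\le\Lambda_1^2$, either vanishes or has modulus $\gtrsim\Lambda_1^{-30}$.
\item[(ii)] Let $k,k',l,l'$ be modes of one box with $\ld_k+\ld_{k'}=\ld_l+\ld_{l'}$ and $\int e_ke_{k'}e_le_{l'}\ne0$. Then $(k_i,k_i')$ is a permutation of $(l_i,l_i')$ for $i=1,2,3$.
\item[(iii)] Every linked pair has the form $\{j\ms_{n'},j\mpp_{n'}\}$ or $\{j\ms_{n'},j\mq_{n'}\}$ with $j$ odd. Here $jk$ denotes the mode $(jk_1,jk_2,jk_3)$ in the box of $k$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:av}]
\emph{Step 1: the modal equations.} For $\ld_k\le\Lambda_1^2$ put $a_k=\la v,\varphi_k\ra$. By Lemma \ref{lem:window}, $a_k-c_k$ is negligible. Test the equation with $\varphi_k$, and use Lemma \ref{lem:window} and $\|F(v)\|_{L^2}\lesssim R^3$. This gives
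\begin{equation}\label{modal}
i\dot a_k=\ld_ka_k+\kappa\Big(\la v,G_k\ra+\mu g\la F(v),e_k\ra+\text{negligible}\Big).
\end{equation}
In particular, $e^{i\ld_k\tau}a_k$ has size $O(R)$ and derivative $O(\kappa\Lambda_1^C)$.

Consider a product $\mathfrak m$ of at most four factors of the form $a_k$, $\bar a_k$ or $e^{i\ld_k\tau}$. Assign the frequency $-\ld_k$ to $a_k$ and the frequency $\ld_k$ to the other two. We call $\mathfrak m$ \emph{resonant} if its total frequency is zero. If it is not resonant, then one integration by parts and Lemma \ref{lem:res}(i) show that
\begin{equation}\label{ibp}
\kappa\int_0^\tau\mathfrak m\,d\tau'\quad\text{is negligible for }\tau\le T_*/\kappa .
\end{equation}
The same holds for sums of $O(\Lambda_1^C)$ such products with coefficients $O(\Lambda_1^C)$.

For $\ld_k\le\Lambda^2$, Lemmas \ref{lem:window} and \ref{lem:tail} give
\begin{equation}\label{lin}
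\la v,G_k\ra=\sum_{\ld_l\le\Lambda_1^2}c_l\la e_l,G_k\ra+O(R\Lambda^{-4}),
\end{equation}
since $\Lambda^3\Lambda_1^{-1/4}=\Lambda^{-4}$. On each box, H\"older's inequality and Lemma \ref{lem:tail} give
\begin{equation}\label{cub}
\|F(v)-F(P_\Lambda v)\|_{L^{6/5}}\lesssim R^2\|v-P_\Lambda v\|_{L^2}\lesssim R^3\Lambda^{-1}.
\end{equation}

\emph{Step 2: almost conserved quantities.} Let $w$ be a real function on the modes with $|w|\le1$, which vanishes outside the levels $n-2,\dots,n+2$. Assume that on each box it has the form $w_1(k_1)+w_2(k_2)+w_3(k_3)$, and that it takes equal values on linked modes. We claim that $I_w=\sum_{\ld_k\le\Lambda^2}w(k)|a_k|^2$ satisfies
\begin{equation}\label{cons}
|I_w(\tau)-I_w(0)|\lesssim R^4\Lambda^{-1}=R^{-16}.
\end{equation}
By \eqref{modal}, and up to a negligible error, $\dot I_w/(2\kappa)$ is equal to
\[
\im\sum_{\ld_k\le\Lambda^2}w(k)\bar c_k\la v,G_k\ra+\mu g\im\Big\la F(v),\sum_{\ld_k\le\Lambda^2}w(k)c_ke_k\Big\ra .
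\]
The first sum has $O(\Lambda^3)$ terms, so inserting \eqref{lin} costs $O(R^2\Lambda^{-1})$. In the second term, the function on the right is $O(R)$ in $L^6$ by Lemma \ref{lem:tail}. So replacing $F(v)$ by $F(P_\Lambda v)$ in each box costs $O(R^4\Lambda^{-1})$, by \eqref{cub}. We then replace every $c_k$ by $a_k$ and discard the non-resonant products by \eqref{ibp}.

By \eqref{hop}, the remaining quadratic terms are, up to a negligible error,
\[
-\kappa^{-1}\im\sum_{\ld_k=\ld_l\le\Lambda^2}\ \sum_\Gamma w(k)\,b_k^\Gamma b_l^\Gamma\,\bar a_ka_l .
\]
This vanishes, because the coefficients are real and symmetric in $k,l$. After symmetrization, the remaining quartic terms are $\mu g/4$ times
\[
\sum_{\ld_k+\ld_{k'}=\ld_l+\ld_{l'}}\big(w(k)+w(k')-w(l)-w(l')\big)\,\im(\bar a_k\bar a_{k'}a_la_{l'})\int e_ke_{k'}e_le_{l'},
\]
where all four eigenvalues are at most $\Lambda^2$. This vanishes by Lemma \ref{lem:res}(ii). Integrating over a time at most $T_*/\kappa$ proves \eqref{cons}.

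\emph{Step 3: the other modes stay empty.} Call $k_1$ \emph{excited} if $k_1\ne1$ in a box $S_{n'}$, or if $k_1\notin\{3m,4m\}$ in a box $B_{n'}$. Call $k_2$ or $k_3$ excited if it differs from one. A mode is principal exactly when none of its indices is excited. We use two kinds of weights.

First, for $|n'-n|\le1$, let $w$ be the indicator function of the following modes with excited $k_1$: all those in $S_{n'}$, those in $B_{n'}$ with $k_1$ odd, and those in $B_{n'-1}$ with $k_1$ even. For odd $j$, the first index $3mj$ of $j\mpp$ is odd and the first index $4mj$ of $j\mq$ is even. Each is excited exactly when $j>1$. So $w$ takes equal values on linked modes, by Lemma \ref{lem:res}(iii).

Second, for one box $D\in\{B_{n-1},S_n,B_n\}$ and $i\in\{2,3\}$, let
\[
w(k)=\mathbf 1_{\{k_i\text{ excited}\}}-\mathbf 1_{\{k_1\text{ excited}\}}
\]
on the modes of $D$, and $w=0$ elsewhere. This weight vanishes on every mode which belongs to a linked pair.

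For all these weights $I_w(0)$ is negligible, by \eqref{data} and Lemma \ref{lem:window}. Apply \eqref{cons} to the weights of the first kind. In each of $B_{n-1},S_n,B_n$, the modes with $\ld_k\le\Lambda^2$ and excited $k_1$ then have total mass $O(R^{-16})$. The weights of the second kind give the same bound for excited $k_2$ and for excited $k_3$. Let $v'$ be the projection of $v$ onto the principal modes. We conclude that
\begin{equation}\label{empty}
\|P_\Lambda v-v'\|_{L^2(D)}\lesssim R^{-8}\qquad\text{for }D=B_{n-1},S_n,B_n .
\end{equation}

\emph{Step 4: the principal modes.} Let $k\in\{\mq_n,\ms_n,\mpp_n\}$, so that $\ld_k=\ld_*$. Multiply \eqref{modal} by $e^{i\ld_*\tau}$ and integrate. As before, we use \eqref{lin} and \eqref{cub} and discard the non-resonant products. By \eqref{hop}, (W2), (W3) and Lemma \ref{lem:res}(iii), the resonant linear terms are those in \eqref{N}.

The resonant part of $\la F(P_\Lambda v),e_k\ra$ is $\mathcal R_k(P_\Lambda v)$, where
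\[
\mathcal R_k(\phi)=\lim_{\tau_1\to\infty}\frac1{\tau_1}\int_0^{\tau_1}e^{i\ld_*\tau'}\la F(e^{i\tau'\Delta_D}\phi),e_k\ra\,d\tau'
\]
and $\Delta_D$ is the Dirichlet Laplacian of the box of $k$. The group $e^{i\tau'\Delta_D}$ preserves the $L^2$ and $H^1_0$ norms. So \eqref{empty} and the H\"older estimate in \eqref{cub} give
\[
|\mathcal R_k(P_\Lambda v)-\mathcal R_k(v')|\lesssim R^2R^{-8}=R^{-6}.
\]
Finally,
\[
\mathcal R_k(v')=\Big(|c_k|^2\int e_k^4+2|c_l|^2\int e_k^2e_l^2\Big)c_k,
\]
where $l$ is the other principal mode of the box. The term with $l$ is absent in $S_n$. After multiplication by $\mu g$, these are the cubic terms in \eqref{N}. The initial value of $Z_n$ differs from $Z_n^0$ by a negligible amount. Hence $|Z_n-\tilde Z_n|\lesssim R^{-6}$.

Since $\im(\mathcal N\cdot\bar Z_n)=0$ and $|\mathcal N|\lesssim R^3$, the $\tau$-derivative of $|\tilde Z_n|^2$ is $O(\kappa R^3R^{-6})$. Thus $|\tilde Z_n|^2=14+O(R^{-3})$, and the proposition follows.
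\end{proof}

It remains to prove the three lemmas.

\subsection{Window correctors}
\begin{proof}[Proof of Lemma \ref{lem:window}]
Let $W=W[\theta]$ with $\|\theta\|_{L^\infty}\le1$, and take $x_\Gamma$ as the origin. By \eqref{trace} and \eqref{W},
\begin{equation}\label{Wb}
\|W\|_{L^6}\lesssim\|\nabla W\|_{L^2}\lesssim h^{3/2},\qquad \|W\|_{L^1(\Gamma)}\lesssim h^3 .
\end{equation}
On each side of $\Pi$, the function $W$ is the Poisson integral of its trace, which is supported in $\bar\Gamma$. Hence
\[
|W(x)|+|x||\nabla W(x)|\lesssim h^3|x|^{-2}\qquad\text{for }|x|\ge2h .
\]
On $|x|\le2h$, H\"older's inequality and \eqref{Wb} bound the $L^{4/3}$ norm of $W$ by $Ch^{13/4}$. Since $|x|^{-2}\in L^{4/3}_{\rm loc}$, we obtain
\begin{gather*}
\|\chi_\Gamma W\|_{H^1}\lesssim h^{3/2},\\
\|\chi_\Gamma W\|_{L^{4/3}}+\|2\nabla\chi_\Gamma\cdot\nabla W+W\Delta\chi_\Gamma\|_{L^{4/3}}\lesssim h^3\sim\kappa .
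\end{gather*}
For $\phi\in H^1_0(\Omega_0)$, Green's formula in the box of $k$ reads
\begin{equation}\label{green}
\int\nabla e_k\cdot\nabla\phi=\ld_k\int e_k\phi-\sum_\Gamma\int_\Gamma\pt e_k\,\phi .
\end{equation}
Applying \eqref{W} to $\chi_\Gamma\phi$ gives
\[
\int\nabla(\chi_\Gamma W)\cdot\nabla\phi=\int_\Gamma\theta\phi-\int(2\nabla\chi_\Gamma\cdot\nabla W+W\Delta\chi_\Gamma)\phi .
\]
Now take $\theta=\pt e_k=O(\ld_k^{1/2})$, rescaling the above bounds by linearity, and add the two identities. The integrals over the windows cancel. This gives the equation for $\tilde e_k$, with
\[
\kappa G_k=-\sum_\Gamma\big(2\nabla\chi_\Gamma\cdot\nabla+\Delta\chi_\Gamma+\ld_k\chi_\Gamma\big)W[\pt e_k],
\]
together with the stated bounds.

If $\ld_l=\ld_k$, test this equation with $e_l$ and use \eqref{green} for $e_l$ with $\phi=\tilde e_k$. We find
\[
\kappa\la e_l,G_k\ra=-\sum_\Gamma\int_\Gamma W[\pt e_k]\,\pt e_l,
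\]
where the sum runs over the windows adjacent to the boxes of both modes. On $\Gamma$, the functions $\pt e_k$ and $\pt e_l$ differ from their values at $x_\Gamma$ by $O(h\ld_k)$. By \eqref{Wb} and the definition of $c_0$, each integral equals $b_k^\Gamma b_l^\Gamma+O(h^4\ld_k^{3/2})$. This is \eqref{hop}.
\end{proof}

\subsection{High modes}
\begin{proof}[Proof of Lemma \ref{lem:tail}]
Let $\chi$ be a cutoff which equals one near the closed windows of $D$, is supported within distance $2h$ of their centers, and satisfies $|\nabla\chi|\lesssim h^{-1}$. Then $(1-\chi)v|_D\in H^1_0(D)$. The $L^6$ bound on $v$ gives
\[
\|\chi v\|_{L^2}\lesssim hR,\qquad \|\nabla((1-\chi)v)\|_{L^2}\lesssim R .
\]
Apply $P_L$ to the two pieces separately and use $Lh\lesssim1$. This gives the first two bounds. The third follows by interpolation between $L^2$ and $L^6$.
\end{proof}

\subsection{Resonances}
\begin{proof}[Proof of Lemma \ref{lem:res}]
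(i) The sum lies in the field $\Q(\sqrt2,\sqrt3,\sqrt5,\sqrt7)$, which has degree $16$. It becomes an algebraic integer after multiplication by a fixed integer, and all its conjugates are $O(\Lambda_1^2)$. The claim follows because the norm of a nonzero algebraic integer has modulus at least one.

(ii) Both triples $(1,\sqrt2,\sqrt3)$ and $(\nu_1,\nu_2,\nu_3)$ are linearly independent over $\Q$. Hence $k_i^2+k_i'^2=l_i^2+l_i'^2$ for each $i$. The integral of the four sines in the variable $x_i$ vanishes unless $\pm k_i\pm k_i'=\pm l_i\pm l_i'$ for some choice of signs. Two numbers are determined, up to order, by their sum and the sum of their squares. This proves (ii).

(iii) By the same independence, the eigenvalues of each box are simple. So a linked pair consists of a mode $k$ of some $S_{n'}$ and a mode of $B_{n'}$ or $B_{n'-1}$. The eigenvalues of these last two boxes, and also $\rho^2$, lie in $\mathbb F=\Q(\sqrt2,\sqrt3)$. Up to a power of $\rho^2$,
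\[
\ld_k=\ld_*k_3^2+\sqrt5\,(k_1^2-k_3^2)+\sqrt7\,(k_2^2-k_3^2).
\]
This lies in $\mathbb F$ only if $k=j\ms_{n'}$ for some $j$. In that case $\ld_k$ is the eigenvalue of $j\mpp_{n'}$ and of $j\mq_{n'}$, and simplicity identifies the other mode. Finally $j$ is odd by (W1).
\end{proof}

\section{Proof of Proposition \ref{prop:chain}}\label{sec4}
Write $\mathcal V=V_0(X)+\vare U(X_-,X,X_+)$, and let $\mathcal I(X)=|q|^2$. By \eqref{N}, $U$ depends on $X_+$ only through a term $\mathcal I(X_+)U_+(X)$. We first describe one uncoupled stage.

\begin{lemma}[A single stage]\label{lem:stage}
There are a zero $X_0$ of $V_0$, a number $\sigma>0$ and coordinates $y=(y^1,y')\in\R\times\R^3$ centered at $X_0$ with the following properties.
\begin{enumerate}
\item[(i)] The linearization of $V_0$ at $X_0$ is $y\mapsto(\sigma y^1,\mathcal Ly')$, where $\mathcal L$ is invertible and $\mathcal Ly'\cdot y'\le0$.
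\item[(ii)] There are two trajectories $\mathcal X^\pm(\tau)$ of $V_0$ on which $|y|\sim\pm y^1\sim e^{\sigma\tau}$ as $\tau\to-\infty$, and
\[
\mathcal I(\mathcal X^\pm(\tau))-\mathcal I(X_0)=\mp\sigma\sech(\sigma\tau)\qquad\text{for all }\tau\in\R .
\]
\item[(iii)] The $y^1$ component of $U_+(X_0)$ is negative.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:chain}]
By (i) and the implicit function theorem, there is $X_\vare=X_0+O(\vare)$ with $\mathcal V(X_\vare,X_\vare,X_\vare)=0$. We treat one of the two families and omit its superscript. Let $y_j$ be the coordinates of $X_j$ minus those of $X_\vare$. Fix a small $\delta_0$, and put $d_j=\min(|y_j|,\delta_0)$, with $d_j=\delta_0$ outside the chart. As long as $|y_j|<\delta_0$, \eqref{chain} gives
\begin{equation}\label{yeq}
\begin{aligned}
\omega_j^{-1}\dot y_j={}&(\sigma y_j^1,\mathcal Ly_j')+\vare\big(\mathcal I(X_{j+1})-\mathcal I(X_\vare)\big)U_+(X_0)\\
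&+O\big(|y_j|^2+\vare|y_j|+\vare d_{j-1}+\vare^2d_{j+1}+\eta\big).
\end{aligned}
\end{equation}

Fix numbers $0<\sigma_-<\sigma'<\sigma<\sigma_+<Q\sigma_-$. The remaining parameters are chosen in this order: $K_0\ge1$ large, $\delta$ small, $L$ large, $\theta$ small, $\vare$ small, and $\eta\le\vare^2$ small. The constants $C,C_1,c$ depend on none of them, and $C_L$ depends only on $K_0,\delta,L$. Put
\[
T_0=\frac{L+\sigma'^{-1}\log(1/\vare)}{1-1/Q},\qquad T_*=T_0+QL .
\]
Let $\tau_\pm<0$ be the first time at which $\pm y^1=\delta$ on $\mathcal X^\pm$, so that $e^{\sigma\tau_\pm}\sim\delta$. Let $y^\pm$ be the coordinates of $\mathcal X^\pm(\tau_\pm)$. Define $P^\pm$ as the point whose coordinates relative to $X_\vare$ are $y^\pm$.

We prove the following statement by downward induction on $n\in[n_2,N]$, the sign being that of the family.
\begin{enumerate}
\item[($H_n$)] There is $t_n\in[0,T_0/\omega_n]$ such that
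\begin{enumerate}
\item[(a)] $\pm y_n^1(t_n)=\delta$ and $|y_n(t_n)-y^\pm|\le\theta$;
\item[(b)] $d_n(t)\le2\delta e^{\sigma_-\omega_n(t-t_n)}$ for $0\le t\le t_n$;
\item[(c)] $\pm y_n^1(t)\ge-\delta/2$ for $0\le t\le t_n$.
\end{enumerate}
\end{enumerate}
This implies the proposition. Indeed, at the earlier of the two times $t_n^+,t_n^-$, both curves $X_n^\pm$ lie in the chart, and by (a) and (c) their $y^1$ coordinates differ by at least $\delta/2$.

Statement $(H_N)$ holds with $t_N=0$. Assume $(H_n)$ for some $n>n_2$. We use the time $\tau=\omega_{n-1}(t-t_n)$ and write $y=y_{n-1}$. We treat the sign $+$. The other sign is handled in the same way, with $-y^1$ in place of $y^1$.

\emph{Step 1: the lower stages have hardly moved.} Let $Y=\max_{n_1\le j<n}d_j$, which vanishes at $t=0$. As long as $Y\le\delta$, \eqref{yeq} and (i) show that the upper derivative of $Y$ with respect to $\tau$ is at most $\sigma_+Y+C\vare d_n+C\eta$. For $\tau\le0$ we have $d_n\le2\delta e^{Q\sigma_-\tau}$ by (b), and $Q\sigma_->\sigma_+$. The time elapsed since $t=0$ is at most $T_*$. So Gronwall's inequality gives, if $\eta$ is small enough in terms of $\vare$,
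\begin{equation}\label{Y}
Y\le C_1\vare\delta e^{Q\sigma_-\tau}\quad(\tau\le0),\qquad Y\le C_L\vare\quad(0\le\tau\le L).
\end{equation}

\emph{Step 2: stage $n$ pushes stage $n-1$.} By (a), \eqref{chain} and continuous dependence, $X_n$ stays within $C_L(\theta+\vare)$ of $\mathcal X^+(Q\tau+\tau_+)$ for $0\le\tau\le L$. Insert this and \eqref{Y} into \eqref{yeq} with $j=n-1$. By (ii) and (iii),
\[
e^{-\sigma L}y^1(L)\ge-C_1\vare\delta+c\vare\int_0^Le^{-\sigma\tau}\sech\big(\sigma(Q\tau+\tau_+)\big)\,d\tau-C_L\vare(\theta+\vare).
\]
Take $L\ge|\tau_\pm|+1$. The part of the integral over $[|\tau_+|/Q,|\tau_+|/Q+1]$ is at least $ce^{-\sigma|\tau_+|/Q}$, which is comparable to $\delta^{1/Q}$. Since $Q>1$, this dominates $C_1\delta$ when $\delta$ is small. For small $\theta$ and $\vare$ we obtain
\[
y^1(L)\ge c\vare\delta^{1/Q}e^{\sigma L}.
\]
On the other hand, (i), \eqref{yeq} and \eqref{Y} give $|y'(L)|\le C\vare(1+L)$. So, if $L$ is large,
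\begin{equation}\label{cone}
y^1\ge K_0\vare,\qquad |y'|\le y^1
\end{equation}
at $\tau=L$.

\emph{Step 3: amplification.} From now on we use only that $d_{n-2}$ and $d_n$ are bounded. While \eqref{cone} holds and $y^1\le\delta$, all terms in \eqref{yeq} other than the linear one are at most $C(\delta+K_0^{-1})y^1$. Hence
\[
\sigma'y^1\le\frac{dy^1}{d\tau}\le\sigma_+y^1,\qquad \frac{d|y'|}{d\tau}\le\frac{\sigma'}2y^1 .
\]
Therefore \eqref{cone} persists, and $y^1$ increases until it reaches $\delta$ at some time $\tau_1$. Using $\vare\le y^1(L)\le C_L\vare$, we find
\begin{equation}\label{tau1}
\sigma_+^{-1}\log\frac{\delta}{C_L\vare}\le\tau_1-L\le\sigma'^{-1}\log\frac\delta\vare .
\end{equation}
Let $t_{n-1}$ be the time $t$ corresponding to $\tau_1$. Then $\omega_{n-1}t_{n-1}\le T_0/Q+\tau_1\le T_0$. All times used so far lie in the range where \eqref{chain} is assumed.

\emph{Step 4: verification of $(H_{n-1})$.} Property (c) follows from \eqref{Y} and \eqref{cone}. On $[L,\tau_1]$ we have $|y|\le\sqrt2\,\delta e^{\sigma'(\tau-\tau_1)}$. For $\tau\le L$, \eqref{Y} and the upper bound in \eqref{tau1} give
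\[
|y|\le C_L\vare e^{\sigma_-(\tau-L)}\le C_L\delta\,e^{-(\sigma'-\sigma_-)(\tau_1-L)}e^{\sigma_-(\tau-\tau_1)} .
\]
By the lower bound in \eqref{tau1}, $\tau_1-L\to\infty$ as $\vare\to0$. This proves (b) for small $\vare$.

It remains to show that $|y(\tau_1)-y^+|\le\theta$ for small $\vare$. Suppose that this fails for a sequence of curves with $\vare\to0$. The translates $y(\tau_1+\cdot)$ solve the equation of $V_0$ up to errors $O(\vare)$, on intervals which exhaust $(-\infty,0]$. By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly to a trajectory of $V_0$ with $y^1(0)=\delta$ and $|y(\tau)|\le2\delta e^{\sigma_-\tau}$ for all $\tau\le0$. Such a trajectory lies on the local strong unstable manifold of $X_0$. By (i), this manifold is a curve which is a graph over the $y^1$ axis, and by (ii) its two branches lie on $\mathcal X^+$ and $\mathcal X^-$. Hence the limit satisfies $y(0)=y^+$, a contradiction. This proves (a) and completes the induction.
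\end{proof}

\subsection{A single stage}
\begin{proof}[Proof of Lemma \ref{lem:stage}]
Put $w=(p+q)/\sqrt2$, $w'=(p-q)/\sqrt2$ and $J=4\sqrt2<7$. Multiply $Z$ by $e^{-i\beta^2\tau}$. By \eqref{ab}, the equation $i\dot Z=\mathcal N$ with $\vare=0$ becomes
\[
i\dot s=\mu(|s|^2-7)s-\tfrac J2w,\qquad i\dot w=-\tfrac J2s,\qquad \dot w'=0 .
\]
Define real functions on $\Sigma$ by $z=|s|^2-7$ and $\bar sw=\mu\xi+i\zeta$. On the invariant sphere $\{w'=0\}$ we have $\xi^2+\zeta^2+z^2=49$ and
\[
\dot z=-J\zeta,\qquad \dot\zeta=z(\xi+J),\qquad \dot\xi=-z\zeta .
\]
Let $X_0$ be the point of this sphere with $z=\zeta=0$ and $\xi=-7$, that is, $w=-\mu s$. Put $\sigma^2=J(7-J)$ and use the coordinates
\[
y^1=\sigma z-J\zeta,\qquad y^2=\sigma z+J\zeta,\qquad y^3+iy^4=w'/s .
\]
The linearized equations are
\[
\dot y^1=\sigma y^1,\qquad \dot y^2=-\sigma y^2,\qquad \dot y^3+i\dot y^4=\tfrac{i\mu J}2(y^3+iy^4),
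\]
which proves (i).

Direct substitution shows that
\[
z=\pm2\sigma\sech(\sigma\tau),\qquad \zeta=-\dot z/J,\qquad \xi=-7+z^2/(2J)
\]
defines two trajectories on the sphere. Along them $y^1=\sigma z+\dot z$ and $|q|^2=|w|^2/2=(7-z)/2$. This proves (ii).

Finally, $U_+$ is induced by $\dot p=-i\mu g_4p$, $\dot q=\dot s=0$. At $X_0$ this gives $\dot w=-i\mu g_4w/2$. Hence $\dot z=0$ and $\dot\zeta=-g_4\xi/2=7g_4/2$, so that $\dot y^1=-7Jg_4/2<0$. This proves (iii).
\end{proof}

\end{document}
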